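# Flat connections at infinity: a dimension formula for skein modules and counterexamples to the Gunningham–Safronov conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an index formula for the dimension of the Kauffman bracket skein module of a closed 3-manifold cut along a separating torus. We evaluate it for two-bridge knots and obtain the dimension for every Dehn surgery on every such knot. The answer counts flat $SL_2(\mathbb C)$ connections at infinity as well as actual flat connections. As a result, the conjecture of Gunningham, Jordan and Safronov identifying the skein module with degree-zero $SL_2(\mathbb C)$ Floer cohomology is false. It fails for a hyperbolic manifold, and by an arbitrarily large amount for integral homology spheres. We also disprove Marché's conjecture for prime manifolds.

## 1. Introduction

### 1.1 The question

Johnson-Freyd [JF, Theorem 3.4] proved that, for a polynomial action with nonsingular top part, the observables modulo integration by parts are isomorphic to the functions on the critical scheme. His hypothesis excludes critical points at infinity. He predicted [JF, §4.3] that an algebraic, nonperturbative Chern–Simons theory would likewise be controlled by the scheme of flat $SL_2(\mathbb C)$ connections.

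The standard algebraic model for the Chern–Simons observables on an oriented 3-manifold $Y$ is the Kauffman bracket skein module. We write $S(Y;R)$ for this module over a ring $R$, $S(Y)$ for it over $F=\mathbb C(A)$, and $S_\zeta(Y)$ for its specialization at $A=\zeta\in\mathbb C^*$. Then $S_{-1}(Y)$ is the coordinate ring of the character scheme $\mathcal X(Y)$ [PS]. For closed $Y$, the space $S(Y)$ is finite-dimensional [GJS, BD, JR].

The following conjecture is a precise form of the prediction. Here $HP^*_\#(Y)$ is the framed Floer cohomology of Abouzaid and Manolescu [AM], the cohomology of a perverse sheaf on the representation scheme $\mathcal R(Y)$.

**Conjecture A** ([GJS, §6.3], [GS, Introduction]). *For closed $Y$, $\dim S(Y)=\operatorname{rank}HP^0_\#(Y)$.*

A related conjecture of Marché is false for connected sums [Bak], but has remained open for prime manifolds.

**Conjecture B** (see [BLP, Conjecture 1(1)]). *For closed prime $Y$, the module $S(Y;\mathbb Z[A^{\pm1}])$ is the direct sum of a free module and a torsion module.*

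### 1.2 Previous results

Detcherry, Kalfagianni and Sikora [DKS] proved that
$$\#\mathcal X(Y)(\mathbb C)\le\dim S(Y)\le\dim\mathbb C[\mathcal X(Y)]$$
whenever $S(Y;\mathbb Q[A^{\pm1}])$ is tame, for instance finitely generated. They computed the dimension for most surgeries on $(2,2n+1)$ torus knots, and for all but finitely many surgeries on the figure-eight knot. For the latter, their method excludes the slopes $0,\pm4$.

Kitaeff [Kit] treated generic surgeries on two-bridge knots by comparison with roots of unity. Other computations concern special families, such as torus bundles [Kin]. Belletti [Bel] gave an upper bound for all closed manifolds. In physics, Gukov and Putrov [GP] found evidence that flat connections at infinity affect the Borel resummation of Chern–Simons theory.

### 1.3 Results

A *knot manifold* is a compact connected oriented 3-manifold $X$ whose boundary is a torus. Put $H=H_1(\partial X;\mathbb Z)$. A *slope* is a primitive element of $H$ up to sign, and $\Delta(\alpha,\beta)=|\alpha\cdot\beta|$.

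**Theorem 1.** *Every knot manifold $X$ determines a finitely supported function $\nu_X$ from slopes to $\mathbb Z_{\ge0}$, and a function $\theta_X:H/2H\to\frac12\mathbb Z$, with the following property. For every closed oriented manifold $Y=X_1\cup X_2$ glued from two knot manifolds,*
$$\dim S(Y)=\frac12\sum_{\alpha,\beta}\nu_{X_1}(\alpha)\,\nu_{X_2}(\beta)\,\Delta(\alpha,\beta)+\frac12\sum_{c\in H/2H}\theta_{X_1}(c)\,\theta_{X_2}(c)+h,\tag{1}$$
*where $h\ge0$, and $h=0$ if $\nu_{X_1}$ and $\nu_{X_2}$ have disjoint supports.*

*In particular, put $\|\alpha\|_X=\sum_\beta\nu_X(\beta)\Delta(\alpha,\beta)$. Then every Dehn filling satisfies*
$$\dim S(X(\alpha))\ge\tfrac12\big(\|\alpha\|_X-\theta_X(0)-\theta_X(\alpha)\big),\tag{2}$$
*with equality whenever $\nu_X(\alpha)=0$.*

For a two-bridge knot $K$ with meridian $\mu$ and longitude $\lambda$, let $\mathcal A_K(M,L)$ be the A-polynomial with multiplicities, including the factor $L-1$. It is defined in §5, and its Newton polygon can be computed from continued fractions [BC]. We place the monomial $M^iL^j$ at $i\mu+j\lambda$.

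**Theorem 2.** *Let $K$ be a two-bridge knot of determinant $2n+1$, with exterior $X$. Then $\nu_X(\beta)$ is the lattice length of an edge parallel to $\beta$ in the Newton polygon of $\mathcal A_K$, and is zero if there is no such edge. Also*
$$\theta_X(0)=n-1,\qquad\theta_X(\lambda)=-n-1,\qquad\theta_X(\mu)=\theta_X(\mu+\lambda)=0.$$
*For every slope $\alpha=p\mu+r\lambda$, without exception,*
$$\dim S(X(\alpha))=\frac12\|\alpha\|_X+\begin{cases}1,&p\text{ even},\\(1-n)/2,&p\text{ odd}.\end{cases}\tag{3}$$

For $n\ge1$ put $k=4n+2$. Take two copies of the exterior of the $(2,2n+1)$ torus knot, with Seifert fibres $f_i=k\mu_i+\lambda_i$. Let $Y_n$ be the gluing with $\mu_1=f_2$ and $f_1=\mu_2$, studied by Motegi [Mot]. Let $\Sigma_n$ be the splice, with $\mu_1=\lambda_2$ and $\lambda_1=\mu_2$.

**Theorem 3.** *The following closed irreducible manifolds have smooth representation schemes. For each, the rank of $HP^0_\#$ is at most the number in the last column.*

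| $Y$ | Feature | $\dim S(Y)$ | Components of $\mathcal R(Y)$ |
|---|---|---|---|
| $4$-surgery on $4_1$ | toroidal | $7$ | $5$ |
| $8$-surgery on $6_1$ | hyperbolic | $21$ | $19$ |
| $Y_n$ | all representations abelian | $k^2/2+n^2$ | $k^2/2$ |
| $\Sigma_n$ | integral homology sphere | $n^2k^2/2+1$ | $n^2k^2/2+1-n^2$ |

*All of them violate Conjecture A. In the first three rows $\mathcal X(Y)$ is finite and reduced, and Conjecture B fails as well.*

The chirality of $6_1$ is fixed in §6.

Section 2 reduces gluing to a tensor product of modules over a quantum torus. Sections 3 and 4 compute its dimension by an equivariant index theorem. Section 5 treats two-bridge knots, §6 gives the examples, and §7 explains the contribution from infinity.

## 2. Cutting along a torus

Let $T$ be a torus. Its skein category over $F$ has finite sets of framed points as objects, and skeins in $T\times[0,1]$ as morphisms. We frame all points and braids by a fixed constant vector field. The category is studied in general in [GJV]. We prove directly the one fact we need.

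**Lemma 2.1.** *If an object $c$ has $k\ge2$ points, then $\mathrm{id}_c$ is a sum of morphisms factoring through objects with $k-2$ points.*

*Proof.* Let $Q$ be the quotient of $\mathrm{End}(c)$ by the ideal of such sums. The braid group of $T$ maps to the units of $Q$. By the Kauffman relation, every half twist maps to $A^{\pm1}$.

Place the points at $(i/k,i/k)\in\mathbb R^2/\mathbb Z^2$. Let $U_i$ and $V_i$ be the braids moving the $i$-th point once around its horizontal and vertical circle. We use three facts.

- Conjugating $U_i$ by the half twist of the points $i,i+1$ gives $U_{i+1}$, up to conjugates of full twists. So in $Q$ each $U_i$ is a power of $A$ times $U_1$.
- The braid $U_1\cdots U_k$ is central, since it comes from a loop of translations of $T$.
- The paths defining $U_1$ and $V_2$ cross once. Their commutator is therefore conjugate to a full twist or its inverse, and $U_1V_2=A^{\pm2}V_2U_1$ in $Q$.

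The first two facts show that $U_1^k$ commutes with $V_2$ in $Q$. The third then gives $A^{2k}=1$ in $Q$, so $Q=0$. ∎

**Proposition 2.2.** *If $Y=X_1\cup_TX_2$, then $S(Y)=S(X_1)\otimes_{S(T)}S(X_2)$.*

*Proof.* By Walker's gluing formula [GJS, §2], $S(Y)$ is the quotient of $\bigoplus_cS(X_1;c)\otimes S(X_2;c)$ by the relations $u\phi\otimes w=u\otimes\phi w$. Here $S(X_i;c)$ is the relative skein module, and $\phi$ runs over the morphisms of the skein category.

Only objects with an even number of points contribute. For these, Lemma 2.1 and induction give $\mathrm{id}_c=\sum_jf_jg_j$, with $g_j:c\to\emptyset$ and $f_j:\emptyset\to c$. Send $u\otimes w$ to $\sum_juf_j\otimes g_jw$. This respects the relations, because for $\phi:c\to c'$,
$$\sum_ju\phi f_j\otimes g_jw=\sum_{i,j}uf'_i\,(g'_i\phi f_j)\otimes g_jw=\sum_iuf'_i\otimes g'_i\phi w.$$
It is inverse to the natural map $S(X_1)\otimes_{S(T)}S(X_2)\to S(Y)$. ∎

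Put $q=-A$. Let $D$ be the $F$-algebra with basis $E_c$, $c\in H$, and product
$$E_aE_b=q^{a\cdot b}E_{a+b}.$$
It has an involution $s:E_c\mapsto E_{-c}$. Superscripts $\pm$ will denote eigenspaces of an involution.

Frohman and Gelca [FG] identify $S(T)$ with $D^+$. After multiplying their generators by $-1$ for $c\notin2H$, a simple closed curve $\alpha$ corresponds to $-(E_\alpha+E_{-\alpha})$. This identification also holds over $\mathbb C[A^{\pm1}]$. We choose the sign of the intersection form so that $S(X)$ is a left $D^+$-module.

An *equivariant module* is a $D$-module with an involution $s$ satisfying $sE_c=E_{-c}s$. As in [BS], put
$$N_X=D\otimes_{D^+}S(X).$$
This is equivariant, and $N_X^+=S(X)$.

The functor $N\mapsto N^+$ is an equivalence from equivariant modules to $D^+$-modules. Indeed, imposing $s=-1$ in $D\rtimes\mathbb Z/2$ forces $E_c^2=1$ for all $c$, and hence $q^4=1$. So $1+s$ generates the unit ideal.

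A gluing map reverses the intersection form. Thus $N_{X_1}$ is a right module over the algebra $D$ of $X_2$, and Proposition 2.2 becomes
$$S(Y)=(N_{X_1}\otimes_DN_{X_2})^+.\tag{4}$$

For a slope $\alpha$ and $\epsilon=\pm1$, let
$$P_{\alpha,\epsilon}=D/D(E_\alpha-\epsilon),$$
with generator $v$ and involution determined by $sv=-v$. The standard description of the skein module of a solid torus by odd Laurent polynomials [FG, BS] says that the solid torus with meridian $\alpha$ has module $P_{\alpha,1}$. Its empty link is $(E_\beta-E_{-\beta})v$, where $\beta$ is a longitude.

Call a basis $(a,b)$ of $H$ *admissible* for $N$ if $N$ is finitely generated over $F[E_a^{\pm1}]$. We then write $x=E_a$ and $y=E_b$.

**Lemma 2.3.** *A $D$-module that is finitely generated over $F[x^{\pm1}]$ is free over it. For every knot manifold $X$, all bases whose first vector avoids finitely many slopes are admissible for $N_X$.*

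*Proof.* A nonzero $D$-module cannot be torsion over both $F[x^{\pm1}]$ and $F[y^{\pm1}]$. For if $w$ is an eigenvector of $x$ after extending scalars, the vectors $y^jw$ have distinct eigenvalues and are independent. This proves the first assertion, since the $F[x^{\pm1}]$-torsion submodule is a finite-dimensional $D$-module.

By [BD, Theorem 1.2], $S(X)$ has finite rank over the polynomial ring generated by any essential simple closed curve in $\partial X$. By Galois descent, $N_X$ has the same rank over the corresponding Laurent polynomial ring. The sum of the ranks over $F[x^{\pm1}]$ and $F[y^{\pm1}]$ is additive, and is positive on nonzero modules. So $N_X$ has finite length.

Choose finitely many generators. Each is killed by some nonzero $P\in D$, since $D$ has infinite rank. Suppose $a$ is not parallel to the difference of two exponents of $P$. Then the highest and lowest coefficients of $P$, as a polynomial in $y$, are monomials in $x$. Hence $D/DP$ is finitely generated over $F[x^{\pm1}]$. ∎

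## 3. An equivariant index theorem

Let $\tau=q^{\pm1}$. A *difference module* is a free $F[x^{\pm1}]$-module $W$ of finite rank, with an $F$-linear bijection $\Phi$ satisfying $\Phi x=\tau^{-2}x\Phi$.

Put $\widehat W=W\otimes F((x^{-1}))$. Let $\deg w$ be the largest degree of a coordinate of $w$ in a fixed basis. We use the standard slope decomposition ([Sau], [Ked, Chapter 14]), calling its slopes *rates* to avoid confusion.

**(D1)** $\widehat W$ is a direct sum of $\Phi$-stable pure subspaces. A subspace $V$ is *pure of rate* $\kappa\in\mathbb Q$ if $\deg\Phi^jw-\deg w-j\kappa$ is bounded for $w\in V\setminus0$ and $j\in\mathbb Z$. In that case $\kappa\dim V$ is the degree of the determinant of $\Phi|_V$, so it is an integer.

**(D2)** Suppose $w,\Phi w,\dots,\Phi^{d-1}w$ is a basis and $\Phi^dw+\sum a_i\Phi^iw=0$. Then the rates, with multiplicity, are the degrees of the roots of $z^d+\sum a_iz^i$.

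These two facts hold over any field of constants and for any nonzero $\tau$, including roots of unity. Rates add under tensor products.

Suppose $W$ also has an involution $s$ with $sx=x^{-1}s$ and $s\Phi=\Phi^{-1}s$. For $j\in\{0,1\}$ and $\eta=\pm1$, the involution $\Phi^js$ acts on the fibre at $x=\eta\tau^j$. Put
$$t_W(j,\eta)=\operatorname{tr}\big(\Phi^js\mid W/(x-\eta\tau^j)W\big)\in\mathbb Z.$$

**Proposition 3.1.** *Let $\kappa_1,\dots,\kappa_d$ be the rates of $W$. The cokernel $H_0$ and kernel $H_1$ of $\Phi-1$ are finite-dimensional, and:*

1. $\dim H_0-\dim H_1=\sum_i|\kappa_i|$;
2. $\operatorname{tr}(s|H_0)+\operatorname{tr}(s|H_1)=\frac12\sum_{j,\eta}t_W(j,\eta)$;
3. $H_1=0$ *if no rate is zero.*

Part 1 is a classical index formula (see [RS]). We prove it together with its equivariant refinement.

*Proof.* We first choose $F[[x^{-1}]]$-lattices $\Lambda\subset\Lambda'$ in $\widehat W$ such that $\Phi-1$ induces a bijection $\widehat W/\Lambda\to\widehat W/\Lambda'$. We do this on each pure summand. The stable lattices below are obtained by summing iterates of any lattice.

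- If $\kappa>0$, take $\Phi^{-1}\Lambda\subset\Lambda$ and $\Lambda'=\Phi\Lambda$. The geometric series inverts $1-\Phi^{-1}$, both on the summand and on $\Lambda$.
- If $\kappa<0$, take $\Phi\Lambda\subset\Lambda=\Lambda'$, and invert $1-\Phi$ in the same way.
- If $\kappa=0$, take $\Phi\Lambda=\Lambda=\Lambda'$. On $x^j\Lambda/x^{j-1}\Lambda$, the map $\Phi$ is $\tau^{-2j}$ times a fixed matrix. So $\Phi-1$ is invertible there for all large $j$, and we replace $\Lambda$ by $x^j\Lambda$ with $j$ large.

The first two cases prove part 3. The construction also gives
$$\dim\Lambda'/\Lambda+\dim\Lambda'/\Phi\Lambda=\sum_i|\kappa_i|.\tag{5}$$

Extend $W$ to two vector bundles on $\mathbb P^1$. The bundle $\mathcal E$ has lattices $\Lambda$ at $\infty$ and $s\Phi\Lambda$ at $0$. The bundle $\mathcal E'$ has lattices $\Lambda'$ at $\infty$ and $s\Lambda'$ at $0$. Multiplying $\Lambda$ and $\Lambda'$ by a large power of $x$, we may assume that neither bundle has higher cohomology. Then the maps
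$$W\to(\widehat W/\Lambda)^2,\quad w\mapsto(w,-s\Phi w),\qquad\quad W\to(\widehat W/\Lambda')^2,\quad w\mapsto(w,sw)$$
are onto, with kernels $\Gamma(\mathcal E)$ and $\Gamma(\mathcal E')$. They intertwine $\Phi-1$, because
$$s(\Phi-1)=(\Phi-1)(-s\Phi).\tag{6}$$

By the snake lemma, $H_0$ and $H_1$ are the cokernel and kernel of $\Phi-1:\Gamma(\mathcal E)\to\Gamma(\mathcal E')$. Riemann–Roch and (5) give part 1. By (6),
$$\operatorname{tr}(s|H_0)+\operatorname{tr}(s|H_1)=\operatorname{tr}(s\mid\Gamma(\mathcal E'))+\operatorname{tr}(s\Phi\mid\Gamma(\mathcal E)).$$
The involutions $s$ and $s\Phi$ cover involutions of $\mathbb P^1$ with fixed points $\pm1$ and $\pm\tau^{-1}$ respectively. By the Atiyah–Bott fixed point formula, each trace on the right is half the sum of the traces on the two fixed fibres. Conjugation by $s$ turns $s\Phi$ at $\pm\tau^{-1}$ into $\Phi s$ at $\pm\tau$. This proves part 2. ∎

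## 4. Proof of Theorem 1

Let $N$ be an equivariant module with an admissible basis $(a,b)$. It is a difference module with $\Phi=y$ and $\tau=q^{a\cdot b}$.

If the rate $u/m$, in lowest terms with $m>0$, has multiplicity $d$, put
$$\nu_N(mb-ua)=d/m.$$
This is an integer by (D1). Let $\nu_N$ vanish on all other slopes. For $i,j\in\{0,1\}$ put
$$\theta_N(ia+jb)=\tfrac12\big(t_N(j,1)+(-1)^it_N(j,-1)\big).$$

**Step 1: the pairing.** Let $N_1$ be a right and $N_2$ a left equivariant module, with a common admissible basis. On $W=N_1\otimes_{F[x^{\pm1}]}N_2$ define
$$\Phi(u\otimes w)=uy^{-1}\otimes yw,\qquad s(u\otimes w)=su\otimes sw.$$
With the same formula for $\Phi$, the module $N_2$ has the free resolution
$$0\to D\otimes_{F[x^{\pm1}]}N_2\xrightarrow{\ \Phi-1\ }D\otimes_{F[x^{\pm1}]}N_2\to N_2\to0.$$
Hence $H_i=\operatorname{Tor}_i^D(N_1,N_2)$. By (6), the natural involution is $s$ on $H_0$ and $-s$ on $H_1$.

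The rates of $W$ are the differences between a rate of $N_2$ and a rate of $N_1$, and
$$mm'\,|u/m-u'/m'|=\Delta(mb-ua,\ m'b-u'a).$$
Also $t_W(j,\eta)=t_{N_1}(j,\eta)\,t_{N_2}(j,\eta)$. For $j=1$, this uses that $s$ conjugates the operator $y^{-1}s$ on the fibre of $N_1$ at $\eta\tau$ to $ys$ on its fibre at $\eta\tau^{-1}$. Proposition 3.1 now gives
$$\dim\operatorname{Tor}_0-\dim\operatorname{Tor}_1=\sum_{\alpha,\beta}\nu_{N_1}(\alpha)\nu_{N_2}(\beta)\Delta(\alpha,\beta),\tag{7}$$
$$\operatorname{tr}(s|\operatorname{Tor}_0)-\operatorname{tr}(s|\operatorname{Tor}_1)=\sum_c\theta_{N_1}(c)\theta_{N_2}(c),\tag{8}$$
where (8) uses the natural involutions. If the supports of $\nu_{N_1}$ and $\nu_{N_2}$ are disjoint, then $\operatorname{Tor}_1=0$.

**Step 2: the modules $P_{\alpha,\epsilon}$.** Any basis with $a\ne\pm\alpha$ is admissible for $P_{\alpha,\epsilon}$. By (D2), $\nu$ is the indicator function of $\alpha$.

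The fibre at $x=\eta\tau^j$ has basis $E_cv$, where $c$ runs over representatives of $H/(\mathbb Za+\mathbb Z\alpha)$. The operator $y^js$ sends $E_cv$ to $-E_{jb}E_{-c}v$. This is a multiple of $E_cv$ exactly when $jb-2c=ia+l\alpha$ for some integers $i,l$. In that case
$$E_{jb}E_{-c}=\tau^{-ij}E_{ia}E_cE_{l\alpha},$$
so the multiple is $-\eta^i\epsilon^l$. Thus $t(j,\eta)=-\sum\eta^i\epsilon^l$, summed over the pairs $(i,l)\in(\mathbb Z/2)^2$ with $ia+l\alpha\equiv jb\pmod{2H}$. In every admissible basis we obtain
$$\theta(0)=-1,\qquad\theta(\alpha)=-\epsilon,\qquad\theta=0\text{ on the other two classes}.$$

**Step 3: independence of the basis.** The left sides of (7) and (8) do not depend on a basis. Given two admissible bases for $N$, pair $N$ with $P_{\alpha,\epsilon}$, where $\alpha$ differs from both first vectors. Both bases then give the same values of
$$\sum_\beta\nu_N(\beta)\Delta(\alpha,\beta)\qquad\text{and}\qquad\theta_N(0)+\epsilon\,\theta_N(\alpha).$$
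The first is a piecewise linear function of $\alpha$ whose corners determine $\nu_N$. The second determines $\theta_N$.

**Step 4: conclusion.** Define $\nu_X$ and $\theta_X$ using $N_X$. Lemma 2.3 provides a common admissible basis for any gluing. Averaging (7) and (8) and using (4) gives (1), with
$$h=\dim\operatorname{Tor}_1^D(N_{X_1},N_{X_2})^+.$$
Step 2 gives (2). ∎

## 5. Two-bridge knots

Let $K$ have determinant $2n+1$ and exterior $X$. We use three known results.

**(L)** The module $S(X;\mathbb C[A^{\pm1}])$ is free of rank $n+1$ over $\mathbb C[A^{\pm1}][\mu]$ [Le1, Theorem 2].

**(R)** The knot group is generated by two meridians $\mu,\mu'$. Every irreducible representation, with a chosen eigenvalue $M$ of $\mu$, is conjugate to a unique one of the form
$$\mu\mapsto\begin{pmatrix}M&1\\0&M^{-1}\end{pmatrix},\qquad\mu'\mapsto\begin{pmatrix}M&0\\z&M^{-1}\end{pmatrix}.$$
The group relation is equivalent to one equation $\varphi(M,z)=0$, monic of degree $n$ in $z$. Let $C\subset\mathbb C^*\times\mathbb C$ be this curve. Its reducible points have $M^2$ a root of the Alexander polynomial. Over each of $M=\pm1$ it has $n$ distinct points, and $\lambda$ has trace $-2$ at them [Ri1, Ri2].

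**(C)** Let $\zeta$ be a primitive $2\ell$-th root of unity, with $\ell$ odd. Threading knots with the Chebyshev polynomial $T_\ell$ makes $S_\zeta(X)$ a module over $S_{-1}(X)=\mathbb C[\mathcal X(X)]$, compatibly with embeddings of 3-manifolds [BW, Le2]. For closed $Y$ and every character $\chi$, the module $S_\zeta(Y)$ has a nonzero quotient on which $\mathbb C[\mathcal X(Y)]$ acts through $\chi$ [DKS, Theorem 2.2].

Let $L(M,z)$ be the upper left entry of the image of $\lambda$, and define
$$\mathcal A_K(M,L)=(L-1)\prod_{\varphi(M,z)=0}\big(L-L(M,z)\big).$$
Its Newton polygon is centrally symmetric, and $\mathcal A_K(\pm1,L)=(L-1)(L+1)^n$.

Put $x=E_\mu$, $y=E_\lambda$, $N=N_X$ and $R=\mathbb C[A^{\pm1}]$. Define $D_R$ and $N_R$ as before, but over $R$.

The ring $D_R$ is Noetherian, and a right $D_R^+$-submodule $I\subset D_R^-$ equals $(ID_R)^-$. So $D_R$ is finitely generated over $D_R^+$. Together with (L), this shows that $N_R$ is finitely generated over $R[x^{\pm1}]$. Thus $(\mu,\lambda)$ is admissible, and $N$ is free of rank $n+1$. It follows that $N_R$ becomes free after inverting a nonzero element of $R$. So for all but finitely many $\zeta$, the specialization $N_\zeta$ is free of rank $n+1$ over $\mathbb C[x^{\pm1}]$.

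### 5.1 The function $\nu_X$

**Lemma 5.1.** *For all but finitely many $\zeta$ as in* (C), *the operator $y^\ell$ on $N_\zeta$ is $\mathbb C[x^{\pm1}]$-linear, with characteristic polynomial $\mathcal A_K(x^\ell,L)$.*

*Proof.* Since $q=-\zeta$ has odd order $\ell$, the elements $E_{\ell c}$ are central. The action in (C) commutes with the boundary skein algebra, so it extends to $N_\zeta$, commuting with $x,y,s$. The trace function of a simple boundary curve $c$ acts as $E_{\ell c}+E_{-\ell c}$. In particular $N_\zeta$ is finitely generated over $\mathbb C[\mathcal X(X)]$.

We claim that its support is all of $\mathcal X(X)$. Since $S_\zeta(X)$ surjects onto the skein module of any Dehn filling, (C) shows that the support contains every character that extends over a filling. Such characters are clearly dense among the abelian ones.

On a component of $C$, the degree of $M^pL$ tends to infinity with $p$. The multiplicities of the zeros of $M^pL-1$ stay bounded, because $p\,dM/M+dL/L$ has a bounded number of zeros on the smooth projective model. So the number of distinct zeros tends to infinity. Every zero in $C$ with $M\ne\pm1$ extends over the filling. This proves the claim.

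Now take a generic $M_0\in\mathbb C^*$. Exactly $n+1$ characters $\chi$ have $\chi(\mu)=M_0+M_0^{-1}$. The space $U=N_\zeta/(x^\ell-M_0)N_\zeta$ has dimension $\ell(n+1)$, and it splits into generalized eigenspaces $U_\chi$.

Each $U_\chi$ is nonzero by the claim, since $s$ exchanges the parts over $M_0$ and $M_0^{-1}$. Each is stable under $x$ and $y$, and taking determinants in $xy=q^{\pm2}yx$ shows that $\ell$ divides $\dim U_\chi$. Hence $\dim U_\chi=\ell$.

The values $\chi(\lambda)$ and $\chi(\mu\lambda)$ determine the eigenvalue of $y^\ell$ on $U_\chi$. It is the eigenvalue of $\lambda$ that accompanies $M_0$. So $y^\ell$ has characteristic polynomial $\mathcal A_K(M_0,L)^\ell$ on $U$. Finally, $U$ is the sum of the $\ell$ fibres over $x^\ell=M_0$, and $y$ permutes them cyclically. The characteristic polynomial on each fibre is therefore $\mathcal A_K(M_0,L)$. ∎

By the lemma, the rates of $N_\zeta$ are the degrees at $M=\infty$ of the roots $L$ of $\mathcal A_K(M,L)$.

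Since $q$ is not a root of unity in $F$, the difference module $N\otimes F(x)$ has a cyclic vector. For all but finitely many $\zeta$, this vector specializes to a cyclic vector, and the coefficients in (D2) keep their degrees. So $N$ has the same rates as $N_\zeta$. This is the description of $\nu_X$ in Theorem 2.

### 5.2 The function $\theta_X$

Multiply each link by $-1$ raised to its linking number with $K$. This induces an involution of $N$ that anticommutes with $x$ and commutes with $y$ and $s$. Hence $t_N(j,1)=t_N(j,-1)$, and
$$\theta_X(\mu)=\theta_X(\mu+\lambda)=0,\qquad\theta_X(0)=t_N(0,1),\qquad\theta_X(\lambda)=t_N(1,1).$$

Formula (4) for the meridian filling says that
$$(N/(x-1)N)^-=S(S^3)=F.\tag{9}$$
So $s$ has exactly one eigenvalue $-1$ on this fibre, and $\theta_X(0)=n-1$.

To find $\theta_X(\lambda)$ we pass to the classical limit. Let $O$ be the localization of $R$ at the ideal generated by $\hbar=q-1$. Let $\widetilde N\subset N$ be the reflexive hull, over $O[x^{\pm1}]$, of the image of $N_R\otimes O$. It is stable under $y$ and $s$. It is projective, because $O[x^{\pm1}]$ is regular of dimension two.

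The quotient $\widetilde N^+/S(X;O)$ has finite length, and $S(X;O)$ is free over $O[x+x^{-1}]$ by (L). So this quotient is zero. Thus $N_0=\widetilde N/\hbar\widetilde N$ is free of rank $n+1$ over $\mathbb C[x^{\pm1}]$, and $N_0^+=\mathbb C[\mathcal X(X)]$.

For generic $M_0$, the fibre of $N_0$ at $M_0$ is identified with $\mathbb C[\mathcal X(X)]/(\operatorname{tr}\mu-M_0-M_0^{-1})$. This algebra has dimension $n+1$ and has $n+1$ maximal ideals. So $y$ has characteristic polynomial $\mathcal A_K(x,L)$ on $N_0$.

The fibre $U=N_0/(x-1)N_0$ therefore splits into $s$-stable generalized eigenspaces $U_1$ and $U_{-1}$ of $y$, of dimensions $1$ and $n$. Traces of involutions are unchanged by reduction modulo $\hbar$. Also, if $u$ is unipotent and $sus=u^{-1}$, then $us=u^{1/2}su^{-1/2}$. It follows that
$$n-1=\operatorname{tr}(s|U_1)+\operatorname{tr}(s|U_{-1}),\qquad\theta_X(\lambda)=\operatorname{tr}(s|U_1)-\operatorname{tr}(s|U_{-1}).$$
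The next lemma then gives $\theta_X(\lambda)=-n-1$.

**Lemma 5.2.** *The involution $s$ acts on $U_1$ by $-1$.*

*Proof.* Suppose it acts by $+1$. Let
$$\psi:\widetilde N\to(\widetilde N/(x-1)\widetilde N)^-\cong O$$
be the projection. Fix $j\ge1$ and put $\mathfrak m=(\hbar,x-1)$.

The operator $y$ acts on the finite-dimensional space $\widetilde N/\mathfrak m^j\widetilde N$. The $\mathfrak m$-adic filtration shows that its only eigenvalues are $\pm1$. Its generalized eigenspaces $Q_1,Q_{-1}$ are stable under $O$ and $s$. They are also stable under $x$, because $x^{-1}yx=q^{\pm2}y$ and $q$ is unipotent on this space.

The module $(Q_1/(x-1)Q_1)^-$ reduces modulo $\hbar$ to $U_1^-=0$, so it vanishes. Hence $\psi$ modulo $\hbar^j$ kills $Q_1$, and
$$\psi\big((y+1)^m\widetilde N\big)\subset\hbar^jO\quad\text{for all large }m.\tag{10}$$

By (9) and the description of the empty link in a solid torus, there is a constant $c\in F^*$ such that the Kauffman bracket in $S^3$ of any $w\in S(X;O)$ equals $c\,\psi((y-y^{-1})w)$. Take
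$$w_m=(\lambda-2)^m\emptyset=(-y^{-1})^m(y+1)^{2m}\emptyset.$$
By (10), the brackets of the $w_m$ tend to zero $\hbar$-adically. But at $A=-1$ the bracket of a link with $i$ components is $(-2)^i$, so the bracket of $w_m$ is $(-4)^m\neq0$. This is a contradiction. ∎

### 5.3 The term $h$ vanishes for every surgery

For the slope $\alpha=p\mu+r\lambda$, the group $\operatorname{Tor}_1(P_{\alpha,1},N)$ is the kernel of $E_\alpha-1$ on $N$.

Suppose $p\ne0$ and this kernel is nonzero. Specializing a nonzero element and applying Lemma 5.1 shows that $M^pL^r=1$ on a component of $\{\mathcal A_K=0\}$. That component is not $L=1$. Every other component surjects onto the $M$-axis $\mathbb C^*$, so by (R) it contains both $(1,-1)$ and $(-1,-1)$. This forces $p$ and $r$ to be even, which is impossible.

If $p=0$, then in Step 1 of §4 we have $W\cong N$, with $\Phi=y$ and involution $-s$. So $h$ is the dimension of the space of $w\in N$ with $yw=sw=w$. Suppose such a $w$ is nonzero. It generates the $D$-submodule $F[x^{\pm1}]w$, and the quotient is free by Lemma 2.3. So $w$ is nonzero in the fibre at $x=\tau$. But $ys$ has trace $-(n+1)$ on that fibre, so it acts there by $-1$. This contradicts $ysw=w$.

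Thus equality holds in (2) for every slope. Substituting the values of $\theta_X$ gives (3), and Theorem 2 is proved. ∎

## 6. Proof of Theorem 3

If $\mathcal R(Y)$ is smooth, the perverse sheaf defining $HP^*_\#(Y)$ is a rank one local system on each component, shifted by the complex dimension $d$ of that component [AM, Theorem 1.4(b)]. In our examples every component will be a point, $SL_2/\mathbb C^*$, $PSL_2$ or $PSL_2\times\mathbb C^*$. Each is homotopy equivalent to a closed connected real $d$-manifold. So each contributes at most $1$ to the rank of $HP^0_\#$.

### 6.1 The two surgeries

We use the A-polynomials of twist knots [HS], with $u=M^2$. For $4_1$, where $n=2$, the nonabelian factor is
$$L^2-(u^2-u-2-u^{-1}+u^{-2})L+1.$$
For $6_1$, where $n=4$, we choose the chirality for which it is
$$\begin{aligned}u^4&+(-2u^2+3u^3+3u^4+u^7-u^8)L\\&+(1-3u-u^2+3u^3+6u^4+3u^5-u^6-3u^7+u^8)L^2\\&+(-1+u+3u^4+3u^5-2u^6)L^3+u^4L^4.\end{aligned}$$
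Both have degree $n$ in $L$, so they equal $\mathcal A_K/(L-1)$ up to a unit. The Newton polygons give
$$\|p\mu+r\lambda\|_{4_1}=|p|+|p-4r|+|p+4r|,$$
$$\|p\mu+r\lambda\|_{6_1}=2|p|+|p-8r|+2|p+4r|.$$
By (3), the skein dimensions of the two surgeries are $12/2+1=7$ and $40/2+1=21$. The first manifold is irreducible and toroidal, and the second is hyperbolic [BrW].

We now count representations, with $p=4$ and $p=8$ respectively. The Alexander polynomials $t^2-3t+1$ and $2t^2-5t+2$ have no roots of unity as zeros. So every reducible representation $\rho$ of $\pi_1Y$ is diagonalizable and has $H^1(Y;\operatorname{Ad}\rho)=0$. These form $p/2+1$ smooth isolated orbits.

An irreducible representation cannot have $M=\pm1$, since $\mu^p\lambda$ would then have trace $-2$. For $M\ne\pm1$ the image of $\mu$ is regular semisimple, so the relation $\mu^p\lambda=1$ is scheme-theoretically the equation $M^pL=1$. Thus
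$$Z=\{M^pL=1\}\subset C$$
is an étale double cover of the irreducible character scheme of $Y$.

Substitute $L=M^{-p}$ in the displayed polynomials. Up to a unit, the result is the norm of $M^pL-1$, so its order of vanishing at $M_0$ is the length of $Z$ over $M_0$. With $\xi=M^2+M^{-2}$, the two results are, up to units,
$$\xi+2\qquad\text{and}\qquad(\xi+2)^2(\xi^5-4\xi^4+5\xi^3-6\xi+5).$$

In both cases the order of vanishing at $M=\pm\sqrt{-1}$ is $n$. Over each of these values, $Z$ contains the $n$ distinct binary dihedral representations, which have $L=1$. So these points are reduced.

The quintic is irreducible modulo $2$, so its roots are simple and differ from $\pm2$. It contributes $20$ further reduced points of $Z$.

Hence $\mathcal R(Y)$ is smooth in both cases. It has $3+2=5$ orbits in the first case and $5+4+10=19$ in the second.

### 6.2 Torus knot gluings

For the $(2,2n+1)$ torus knot, $C$ consists of $n$ disjoint smooth curves, each mapping isomorphically to $\mathbb C^*$ by $M$. The fibre $f=k\mu+\lambda$ maps to $-I$ on all of them. Hence $\mathcal A_K=(L-1)(L+M^{-k})^n$, and
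$$\nu(\lambda)=1,\qquad\nu(f)=n.$$

For both $Y_n$ and $\Sigma_n$, the two supports are disjoint and $\lambda_2\equiv\mu_1\pmod{2H}$. So $h=0$, and the second sum in (1) is $(n-1)^2$. Both manifolds are irreducible, being unions of irreducible manifolds along an incompressible torus.

Recall that a reducible representation of a knot group kills the longitude, which lies in the second derived subgroup.

**The manifolds $Y_n$.** Here $\Delta(\lambda_1,\lambda_2)=k^2-1$, and the other three distances are $1$. So
$$\dim S(Y_n)=\tfrac12\big(k^2-1+2n+n^2+(n-1)^2\big)=k^2/2+n^2.$$
The group $H_1(Y_n)$ is cyclic of odd order $k^2-1$, generated by either meridian.

Suppose a representation is irreducible on $X_1$. Then $\mu_2=f_1$ has central image, so the representation is central on $X_2$. Then $\mu_1=f_2$ has central image, which is absurd. By symmetry, every representation is reducible on both sides.

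It therefore kills both longitudes, so the images of the meridians have odd order. All roots of the Alexander polynomial have even order, so both restrictions are abelian. The meridians commute, so the whole representation is abelian. This gives $k^2/2$ conjugacy classes.

For a nontrivial character of $H_1(Y_n)$, the twisted cohomology of the torus and of both exteriors vanishes. Mayer–Vietoris then gives $H^1(Y_n;\operatorname{Ad}\rho)=0$ for every $\rho$. So $\mathcal R(Y_n)$ is smooth.

**The splices $\Sigma_n$.** Here $\Delta(f_1,f_2)=k^2-1$, and the other three distances are $1$. So
$$\dim S(\Sigma_n)=\tfrac12\big(1+2n+n^2(k^2-1)+(n-1)^2\big)=n^2k^2/2+1.$$

A representation that is reducible on one side kills the meridian of the other side. It is then trivial on that other side, and hence trivial altogether. The trivial representation is a smooth isolated point, since $\Sigma_n$ is a homology sphere.

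For any other representation, the eigenvalues of $\mu_1,\lambda_1$ satisfy
$$M^kL=-1,\qquad ML^k=-1.$$
These equations have $k^2-1$ solutions, all transverse. Only $(-1,-1)$ has a coordinate equal to $\pm1$.

That solution gives no representation. The unipotent parts $g_1,g_2$ of the images of $\mu_1,\mu_2$ would satisfy $g_2=g_1^{-k}$ and $g_1=g_2^{-k}$. Both would be trivial, so the meridians would be central.

Now take one of the other solutions, up to inversion, and one of the $n^2$ pairs of components of $C$. This fixes an irreducible character on each side. The gluings form one component of $\mathcal R(\Sigma_n)$, isomorphic to $PSL_2\times\mathbb C^*$. There are $n^2(k^2-2)/2$ such components.

At these representations each $H^1(X_i;\operatorname{Ad}\rho)$ is a line, and the two lines span $H^1(T;\operatorname{Ad}\rho)$ by transversality. Mayer–Vietoris gives
$$H^1(\Sigma_n;\operatorname{Ad}\rho)\cong H^0(T;\operatorname{Ad}\rho)=\mathbb C.$$
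So the tangent space to $\mathcal R(\Sigma_n)$ has dimension $4$, and the scheme is smooth. This completes the table and disproves Conjecture A.

### 6.3 Conjecture B

Suppose $S(Y;\mathbb Z[A^{\pm1}])$ is the sum of a free module and a torsion module. The free summand has rank $\dim S(Y)$. Specializing at $A=-1$ gives $\dim S(Y)\le\dim\mathbb C[\mathcal X(Y)]$.

In the first three rows of the table, $\mathcal R(Y)$ is smooth and each component is an orbit. So $\mathcal X(Y)$ is finite and reduced, and $\dim\mathbb C[\mathcal X(Y)]$ is the number in the last column. The inequality fails in each case. ∎

## 7. The contribution from infinity

**What formula (3) counts.** Let $\overline C$ be the smooth projective model of $C$, and let $p\ne0$. The function $M^pL^r$ has degree $\|\alpha\|_X-|p|$ on $\overline C$. For odd $p$, it equals $1$ at $n$ parabolic points, whether or not those representations extend over the filling. Let $m_\alpha$ be the number of zeros of $M^pL^r-1$ on $\overline C$, with multiplicity, minus $n$ if $p$ is odd. Then (3) reads
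$$\dim S(X(\alpha))=\big(\lfloor|p|/2\rfloor+1\big)+m_\alpha/2.$$
The first term counts abelian characters. The second counts nonabelian solutions of the surgery equation up to $M\mapsto M^{-1}$, *including those at ideal points of $C$*. Each surgery in §6.1 has four ideal solutions, and they account for its two extra dimensions.

**A check.** For the figure-eight and $(2,2n+1)$ torus knots, (3) agrees with the dimensions in [DKS] wherever those were computed. Moreover, their formula for almost all figure-eight surgeries determines the right side of (2). So the lower bound $7$ for the $4$-surgery follows from Theorem 1 and [DKS] alone, without §5.

**What remains open.** Our examples show that the hypothesis of no critical points at infinity in [JF] cannot be dropped in Chern–Simons theory, even when the critical scheme is finite and reduced. They do not contradict a version of Conjecture A for the $(A+1)$-adically completed skein module. We also make no claim about non-Haken manifolds in general.
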